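\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Ss}{\mathbb{S}}
\newcommand{\mc}{\mathcal}
\newcommand{\eps}{\varepsilon}
\newcommand{\MA}{\mathcal{M}_{\mathrm{Anosov}}}
\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Generic injectivity and generic rigidity]{Generic injectivity of the X-ray transform in families and generic marked length spectrum rigidity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a closed manifold of dimension $\geq 3$, we show that the Anosov metrics whose X-ray transform fails to be solenoidally injective in some degree form a set of infinite codimension: a generic translation moves any given compact family of metrics off this set. In each degree, injectivity is a $C^2$-open condition. This strengthens the generic injectivity theorem of Ceki\'c and Lefeuvre.

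We also prove its global nonlinear counterpart. Outside a set of infinite codimension, an Anosov metric is determined by its marked length spectrum among \emph{all} Anosov metrics. Thus the Burns--Katok conjecture holds for generic metrics, and we deduce the same for Michel's conjecture. One step of the proof shows that every topological conjugacy between contact Anosov flows is smooth.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Throughout, $M$ is a closed connected manifold of dimension $n\geq 3$, and $\mc{E}:=C^\infty(M,\otimes^2_ST^*M)$ carries the $C^\infty$-topology. A metric $g$ is \emph{Anosov} if its geodesic flow $\varphi_t$ on the unit tangent bundle $SM$, with generator $X$, preserves a splitting
\[
T(SM)=\R X\oplus E_s\oplus E_u
\]
in which $E_s$ is exponentially contracted in the future and $E_u$ in the past. These metrics form a $C^2$-open set $\MA\subset\mc{E}$, which contains the negatively curved ones.

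\subsection{Generic injectivity of the X-ray transform in families}

For $g\in\MA$, each non-trivial free homotopy class $c$ contains exactly one closed geodesic $\gamma_g(c)$. Write $L_g(c)$ for its length. A symmetric $m$-tensor $f$ defines a function $\pi_m^*f(x,v):=f_x(v,\dots,v)$, and its \emph{X-ray transform} is
\[
I_m^gf(c):=\frac{1}{L_g(c)}\int_{\gamma_g(c)}\pi_m^*f .
\]
It vanishes on the \emph{potential} tensors $Dp$, where $D$ is the symmetrized covariant derivative. One calls $I^g_m$ \emph{s-injective} if it vanishes on no other smooth tensor. Put
\[
\mc{R}_m:=\{g\in\MA \mid I_m^g \text{ is s-injective}\},\qquad \mc{R}:=\bigcap_{m\geq0}\mc{R}_m .
\]
It is conjectured that $\mc{R}=\MA$. The following is known on closed Anosov manifolds:
\begin{itemize}
\item s-injectivity holds for $m\leq1$ \cite{DS}, in non-positive curvature \cite{CS}, and on surfaces \cite{Gui};
\item for $n\geq3$, the set $\mc{R}_m$ is open and dense in the $C^{k_0}$-topology for some large $k_0$, so that $\mc{R}$ is residual. This is the main theorem of Ceki\'c and Lefeuvre \cite[Theorem 1.1]{CL}.
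\end{itemize}
The last statement does not exclude that $\MA\setminus\mc{R}$ contains hypersurfaces, which a path of metrics could be forced to cross. We use a much stronger notion of smallness. A set $\mc{B}\subset\mc{E}$ is \emph{thin} if $\mc{B}+\mc{K}$ is nowhere dense for every compact set $\mc{K}\subset\mc{E}$. It is \emph{negligible} if it is a countable union of thin sets. A negligible set is meagre and contains no submanifold of finite codimension.

\begin{theorem}\label{thm:linear}
Let $M$ be a closed connected manifold of dimension $\geq3$.
\begin{enumerate}
\item For every $m\geq0$, the set $\mc{R}_m$ is open in the $C^2$-topology.
\item The set $\MA\setminus\mc{R}$ is negligible.
\end{enumerate}
\end{theorem}

Taking $\mc{K}=\{0\}$ gives \cite[Theorem 1.1]{CL} with $k_0=2$. The conjecture $\mc{R}=\MA$ is not settled here.

\subsection{Rigidity problems}

\subsubsection{The marked length spectrum}

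The transform $I_2^g$ is the linearization of the \emph{marked length spectrum} $g\mapsto L_g$. Call $g\in\MA$ \emph{rigid} if for every $g'\in\MA$ with $L_{g'}=L_g$ there is a diffeomorphism $\phi$, homotopic to the identity, with $\phi^*g'=g$. The conjecture of Burns and Katok \cite{BK}, in its Anosov form, says that all Anosov metrics are rigid.

This is known on surfaces \cite{Cro,Ota,GLP}. In higher dimensions, locally symmetric metrics are rigid among negatively curved ones \cite{Ham,BCG}. Uniqueness also holds when $g'$ is \emph{close} to a metric $g\in\mc{R}_2$ \cite{GL,GKL}, hence locally near a generic metric \cite{CL}. Our second theorem removes the closeness assumption.

\begin{theorem}\label{thm:nonlinear}
Let $M$ be a closed connected manifold of dimension $\geq3$. The Anosov metrics on $M$ that are not rigid form a negligible set.
\end{theorem}

Only $g$ is required to be generic; the competitor $g'$ is an arbitrary Anosov metric. Let $\mc{G}$ be the set of rigid metrics in $\mc{R}$.

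\begin{corollary}[of Theorems \ref{thm:linear} and \ref{thm:nonlinear}]\label{cor:families}
Let $\mc{K}\subset\mc{E}$ be a countable union of compact sets. For $h$ in a residual subset of $\mc{E}$, every Anosov metric in $\mc{K}+h$ belongs to $\mc{G}$. Moreover, the inclusion $\mc{G}\hookrightarrow\MA$ is a weak homotopy equivalence.
\end{corollary}

For instance, $\mc{K}$ may be any continuous family with finitely many parameters, or the space of all real analytic tensors. An application to the boundary rigidity of simple metrics is given in \S\ref{sec:boundary}.

\subsubsection{Conjugacies of contact Anosov flows}

Anosov metrics with the same marked length spectrum have conjugate geodesic flows, but the conjugacy is a priori only H\"older. The proof of Theorem \ref{thm:nonlinear} therefore needs the next result. A \emph{contact Anosov flow} is an Anosov flow on a closed manifold which is the Reeb flow of a smooth contact form.

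\begin{theorem}\label{thm:smooth}
Let $\varphi_t$ and $\varphi'_t$ be contact Anosov flows, and let $\Phi$ be a homeomorphism with $\Phi\circ\varphi_t=\varphi'_t\circ\Phi$ for all $t$. Then $\Phi$ is a $C^\infty$-diffeomorphism and preserves the contact forms. In particular, Anosov metrics with the same marked length spectrum have the same volume.
\end{theorem}

The three-dimensional case goes back to Feldman and Ornstein \cite{FO}. In higher dimensions, Gogolev and Rodriguez Hertz \cite{GRH1,GRH2} proved regularity of the conjugacy under bunching and pinching assumptions. Hamenst\"adt \cite{Ham} proved the equality of volumes in negative curvature when one of the Anosov splittings is $C^1$.

\subsection{Strategy of proof, organization of the paper}

In Theorems \ref{thm:linear} and \ref{thm:nonlinear}, each exceptional metric $g$ comes with a witness $y$: a non-polynomial solution of a transport equation, or a non-isometric competitor. We linearize the equation satisfied by $(g,y)$ and find a large space of oscillating variations of $g$ that no variation of $y$ can compensate. An entropy count, in the tradition of \cite{KT}, then shows that the exceptional set is negligible.

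The idea of testing with high-frequency variations comes from \cite{CL}, as does the algebraic fact in Lemma \ref{lem:restriction}. That paper computes the second variation of an eigenvalue at one metric. We instead estimate the difference between two exceptional pairs, which is what allows us to treat families and the nonlinear problem.

For Theorem \ref{thm:smooth}, we look for smooth functions on unstable leaves that are matched by $\Phi$, as in \cite{GRH1}. They come from the temporal distance, which cannot be differentiated when the foliations are only H\"older. We regard it as a smooth function of the \emph{jet} of a leaf, and differentiate it along a semialgebraic set containing the jets that occur. The combination of Taylor approximation and semialgebraic geometry is borrowed from Yomdin \cite{Yom}.

Known results are collected in \S\ref{sec:prelim}, and three lemmas on polynomials are proved in \S\ref{sec:poly}. The entropy count is in \S\ref{sec:criterion}. Theorems \ref{thm:linear}, \ref{thm:smooth} and \ref{thm:nonlinear} are proved in \S\ref{sec:linear}, \S\ref{sec:smooth} and \S\ref{sec:nonlinear} respectively.

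\section{Technical preliminaries}\label{sec:prelim}

We write $\|f\|_s:=\|(1+\Delta)^{s/2}f\|_{L^2}$, for a fixed non-negative Laplacian on the bundle at hand. These norms increase with $s$ and satisfy $\|f\|_k^2\leq\|f\|_s\|f\|_{2k-s}$. In this section $g$ is Anosov.

\subsection{The unit tangent bundle}\label{ssec:geometry}

See \cite{Pat,Kli,PSU} for the following facts. Let $\pi:SM\to M$ be the projection, $\V:=\ker d\pi$, and $\alpha$ the Liouville form. The spaces $\V,E_s,E_u$ are pairwise transverse Lagrangians in $(\ker\alpha,d\alpha)$. For any Lagrangian $L$, the times at which $d\varphi_t(L)\cap\V\neq\{0\}$ are isolated. There are no conjugate points, so $M$ is aspherical. Two geodesics of the universal cover that stay at bounded distance coincide.

The bundles $E_u,E_s$ are graphs of symmetric endomorphisms $U_\pm$ of $v^\perp$. These are continuous and differentiable along the flow, $U_+-U_-$ is invertible, and
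\begin{equation}\label{eq:riccati}
XU_\pm+U_\pm^2+R=0,\qquad R:=R(\bullet,v)v .
\end{equation}
The vertical and horizontal gradients satisfy $[X,\nabla_\V]=-\nabla_\HH$. For $w\in C^\infty(SM)$, the Pestov identity reads, in $L^2$,
\begin{equation}\label{eq:pestov}
\|\nabla_\V Xw\|^2=\|X\nabla_\V w\|^2-\langle R\nabla_\V w,\nabla_\V w\rangle+(n-1)\|Xw\|^2 .
\end{equation}

By the Liv\v{s}ic theorem \cite{FH,LMM}, a H\"older (resp.\ smooth) function with zero integral on every periodic orbit equals $Xw$, with $w$ H\"older (resp.\ smooth).

\subsection{The generalized X-ray transform}

In $T^*(SM)\setminus0$, let $\V^*$, $\mathrm{Char}$ and $E^*_{s/u}$ be the annihilators of $\V$, $X$ and $\R X\oplus E_{s/u}$. Let $\widehat\varphi_t$ be the cotangent lift of the flow. The cone $\V^*$ is disjoint from $E_s^*\cup E_u^*$, and it contains $\WF(\pi_m^*f)$ for every distribution $f$.

Guillarmou's operator is defined by $\Pi F:=\int_\R F\circ\varphi_t\,dt$ for $F$ of mean zero, in the weak sense, and $\Pi 1:=0$. Set $\Pi_m:=\pi_{m*}(\Pi+1\otimes1)\pi_m^*$. We use four properties.
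\begin{enumerate}
\item[(P1)] For $s>0$, $\Pi:H^s\to H^{-s}$ is bounded and $X\Pi=0$. If $w,Xw\in H^s$, then $\Pi Xw=0$. See \cite[Theorem 1.1]{Gui} and \cite[\S2.2]{GKL}.
\item[(P2)] If $\Gamma$ is a closed cone disjoint from $E_s^*\cup E_u^*$, then $\Pi$ extends continuously to $\mc{D}'_\Gamma$, and for $F\in\mc{D}'_\Gamma$,
\[
\WF(\Pi F)\subset E_s^*\cup E_u^*\cup\bigcup_{t\in\R}\widehat\varphi_t(\Gamma\cap\mathrm{Char}).
\]
This follows from \cite[Proposition 3.3]{DZ} and $X\Pi=0$.
\item[(P3)] The operator $\Pi_m$ is pseudodifferential of order $-1$, elliptic on $\ker D^*$, and $\Pi_mD=0$. It is injective on $\ker D^*$ if and only if $I_m^g$ is s-injective. See \cite{Gui} and \cite[\S2.2]{GKL}.
\item[(P4)] For $\beta\in C^\infty(SM)$, the operator $\pi_{0*}\beta\,\Pi\,\pi_2^*$ is pseudodifferential of order $-1$. Its principal symbol is a positive multiple of
\[
h\mapsto|\xi|^{-1}\int_{S_xM\cap\ker\xi}\beta(x,v)\,h(v,v)\,dv .
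\]
This is a case of \cite[Proposition 4.1]{CL}.
\end{enumerate}

\subsection{The marked length spectrum}

We use three standard facts.
\begin{enumerate}
\item[(L1)] If $g,g'\in\MA$ and $L_g=L_{g'}$, the geodesic flows are conjugate by a homeomorphism $\Phi$ such that $\pi\circ\Phi$ is homotopic to $\pi$. This follows from the orbit equivalence of \cite[Appendix B]{GKL} and the Liv\v{s}ic theorem.
\item[(L2)] There are $\nu,k,C>0$ such that, for $\|h\|_k\leq1/C$ and all $c$,
\[
L_{g+h}(c)=L_g(c)+\int_{\gamma_g(c)}\left(\tfrac12\pi_2^*h+r_h\right),\qquad\|r_h\|_{C^\nu(SM)}\leq C\|h\|_k^2 .
\]
Indeed, structural stability gives $L_{g+h}(c)=\int_{\gamma_g(c)}a_h$ for a $C^2$ map $H^k\ni h\mapsto a_h\in C^\nu(SM)$, see \cite{LMM,GKL}. Take for $r_h$ the remainder of its first order Taylor expansion, and use the first variation of length.
\item[(L3)] Every $b\in\MA$ has a neighbourhood in which each metric $g'$ satisfies $D_b^*(\phi^*g')=0$ for some diffeomorphism $\phi$ close to the identity \cite[Lemma 4.1]{GL}. This is a quasilinear elliptic system for $\phi$, so $\phi$ is smooth.
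\end{enumerate}

\subsection{Homogeneous functions}

To compare different metrics we work on $TM\setminus0$. Let $\mc{H}_j$ be the space of smooth functions with $u(x,tv)=t^ju(x,v)$ for all $t\in\R\setminus\{0\}$. Let $\mc{P}_j\subset\mc{H}_j$ consist of the fibrewise polynomials, that is, of the symmetric $j$-tensors. Norms are taken on the unit sphere bundle of a fixed background metric, and
\[
\|F\|_\V:=\|F\|_0+\|\nabla_\V F\|_0 .
\]
Let $Q$ be the fibrewise orthogonal projection of $\mc{H}_j$ with kernel $\mc{P}_j$, and put $\mc{F}_m:=Q\mc{H}_{m-1}$. The geodesic spray
\begin{equation}\label{eq:spray}
X_g=v_i\partial_{x_i}-\Gamma^i_{jk}v_jv_k\partial_{v_i}
\end{equation}
maps $\mc{H}_{m-1}$ to $\mc{H}_m$ and acts on $\mc{P}_{m-1}$ as $D$. In view of \cite{DS}, we assume $m\geq2$ from now on.

\begin{lemma}\label{lem:witness}
If $g\notin\mc{R}_m$, there is $u\in\mc{F}_m\setminus\{0\}$ with $QX_gu=0$. If $g\in\mc{R}_m$, this equation has no non-zero solution in the $H^1$-closure of $\mc{F}_m$.
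\end{lemma}

\begin{proof}
Suppose that $I_m^gf=0$ and $f$ is not potential. Then $\pi_m^*f=Xw$ for a smooth $w$ on $SM$, which we may take of parity $(-1)^{m-1}$. Extend $w$ to an element of $\mc{H}_{m-1}$. It is not a polynomial, and $u:=Qw$ is a solution.

Now let $g\in\mc{R}_m$ and let $u$ be an $H^1$ solution. Then $X_gu=\pi_m^*(Dp+f)$ with $p\in H^1$, $f\in L^2$ and $D^*f=0$. The function $w:=u-\pi_{m-1}^*p\in H^1(SM)$ solves $Xw=\pi_m^*f$. Let $J_\eps$ be Friedrichs mollifiers. In
\[
XJ_\eps w=J_\eps\pi_m^*f+[X,J_\eps]w ,
\]
the first term tends to $\pi_m^*f$ in $\mc{D}'_{\V^*}$ and the second tends to $0$ in $H^1$. By (P1) and (P2), $\Pi\pi_m^*f=0$. As $\pi_m^*f$ has mean zero, (P3) shows that $f$ is smooth and then that $f=0$. By ergodicity $w$ is constant on $SM$, and by parity this constant is zero when $m$ is even. In either case $u$ is a fibrewise polynomial, so $u=Qu=0$.
\end{proof}

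\section{On polynomials}\label{sec:poly}

Let $P_j$ be the space of homogeneous polynomials of degree $j$ on $\R^n$, also viewed as functions on $\Ss^{n-1}$.

\subsection{Restriction to hyperplanes}

The first lemma is a variant of \cite[Lemma 3.3]{CL}, for which we give a short proof.

\begin{lemma}\label{lem:restriction}
Let $u\in C^\infty(\R^n\setminus0)$ satisfy $u(tv)=t^{m-1}u(v)$ for $t\neq0$, and suppose $u\notin P_{m-1}$. There are $\xi\neq0$ and a quadratic form $a$ such that $a(v,v)\,\partial_\xi u(v)$ is not a polynomial on $\xi^\perp$.
\end{lemma}

\begin{proof}
Suppose not. Fix $\xi$ and two independent linear forms $l_1,l_2$ on $\xi^\perp$. The polynomials $p_i:=l_i^2\partial_\xi u$ satisfy $l_2^2p_1=l_1^2p_2$, so $l_1^2$ divides $p_1$. Hence $\partial_\xi u|_{\xi^\perp}$ is a polynomial of degree $m-2$.

Consider the space of smooth complex functions on $\Ss^{n-1}$ whose normal derivative along every equator is the restriction of a polynomial of degree $\leq m-2$. It is closed, $\mathrm{O}(n)$-invariant, and contains $u$. If $u$ has a non-zero spherical harmonic of degree $k\geq1$, then by irreducibility this space contains $(v_1+iv_2)^k$. The normal derivative of this function on $\{v_1=0\}$ is $k(iv_2)^{k-1}$. On the unit circle of the $(v_2,v_3)$-plane it has degree $k-1$, so $k\leq m-1$. Together with the parity of $u$, this gives $u\in P_{m-1}$, a contradiction.
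\end{proof}

\subsection{Division by a linear form}

\begin{lemma}\label{lem:division}
Let $\delta>0$.
\begin{enumerate}
\item There is $C_\delta$ such that, for all unit vectors $\omega$ and all $\phi\in L^2(\Ss^{n-1})$,
\[
\dist_{H^{-1}}(\phi,P_{m-1})\leq\delta\|\phi\|_{L^2}+C_\delta\dist_{H^{-1}}\big((\omega\cdot v)\phi,P_m\big).
\]
\item If $b\in C^\infty(\Ss^{n-1})$ agrees with no element of $P_m$ on $\{v_1=0\}$, there is a smooth $\psi\perp P_m$ with $\int\psi b=1$ and $\|v_1\psi\|_{L^2}<\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Both parts rest on one observation: if $\phi\in L^2$ and $v_1\phi$ is smooth, then $v_1\phi$ vanishes on $\{v_1=0\}$.

(1) We may assume $\omega\cdot v=v_1$ and $\phi\perp P_{m-1}$. If the claim fails, there are $\phi_j\perp P_{m-1}$ with $\|\phi_j\|_{L^2}=1$, $\|\phi_j\|_{H^{-1}}\geq\delta$ and $\dist_{H^{-1}}(v_1\phi_j,P_m)\to0$. A weak limit $\phi$ is non-zero, orthogonal to $P_{m-1}$, and satisfies $v_1\phi\in P_m$. By the observation this polynomial is divisible by $v_1$. Thus $\phi\in P_{m-1}$, a contradiction.

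(2) Otherwise $|\int\psi b|\leq\delta^{-1}\|v_1\psi\|_{L^2}$ for all smooth $\psi\perp P_m$. By the Hahn--Banach theorem, $b=v_1\phi+p$ with $\phi\in L^2$ and $p\in P_m$. By the observation, $b=p$ on $\{v_1=0\}$.
\end{proof}

\subsection{A Markov inequality at one point}

The next lemma provides a substitute for a tangent plane to a set with no regularity.

\begin{lemma}\label{lem:markov}
Let $\varpi:\R^L\to\R^d$ be a linear surjection and $\ell\geq1$. There is $C=C(\varpi,\ell)$ with the following property. If $\Gamma\subset\R^L$ is bounded and $\varpi(\Gamma)$ contains a ball $B$ of radius $\eps$, then there are a point $\gamma\in\Gamma$ and a linear right inverse $W$ of $\varpi$ such that
\[
\|dq_\gamma\circ W\|\leq C\eps^{-1}\sup_\Gamma|q|\qquad\text{for all polynomials $q$ of degree}\leq\ell .
\]
\end{lemma}

\begin{proof}
Consider the seminorm $\|q\|:=\sup_\Gamma|q|$. Lift an Auerbach basis of the associated normed space, and add a basis of the null space. This gives a basis $q_1,\dots,q_J$ with $\delta_i:=\|q_i\|\in\{0,1\}$ and $|c_i|\delta_i\leq\|\sum_jc_jq_j\|$. Let
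\[
\Omega:=\{\gamma\in\R^L \mid |q_i(\gamma)|\leq\delta_i\text{ for all }i\}\supset\Gamma .
\]
Given $A>0$, call $\gamma\in\Omega$ \emph{good} if some right inverse $W$ satisfies $\|(dq_i)_\gamma\circ W\|\leq A\delta_i/\eps$ for all $i$, and \emph{bad} otherwise. It suffices to find $A=A(\varpi,\ell)$ for which $\Gamma$ contains a good point.

If all points of $\Gamma$ are bad, the bad set projects onto a set containing $B$. By the Tarski--Seidenberg theorem, the bad sets form a single semialgebraic family, with parameters $A$, $B$, the $\delta_i$ and the coefficients of the $q_i$. Definable choice gives a section $\sigma$ of $\varpi$ over $B$, with values in the bad set, which is semialgebraic jointly in the point and the parameters. It is differentiable almost everywhere. By uniform finiteness, the number of intervals of monotonicity of $q_i\circ\sigma$ on any line is bounded in terms of $\varpi,\ell$ alone. (See \cite[Chapters 3, 6 and 7]{vdD} for these facts.)

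Since $|q_i\circ\sigma|\leq\delta_i$, integration along coordinate lines shows that the mean of $\|d(q_i\circ\sigma)\|$ over $B$ is at most $C_0\delta_i/\eps$, with $C_0=C_0(\varpi,\ell)$. So there is a point $y$ where $\sigma$ is differentiable and $\|d(q_i\circ\sigma)_y\|\leq JC_0\delta_i/\eps$ for all $i$. If $A\geq JC_0$, the choice $W=d\sigma_y$ shows that $\sigma(y)$ is good, a contradiction.
\end{proof}

\section{A criterion for negligibility}\label{sec:criterion}

Fix a finite atlas of $M$ and $\chi\in C_c^\infty((-1,1)^{n-1})$ with $\int\chi^2=1$. A \emph{box} is a coordinate system $x=(x_1,x')$ whose range contains $[-1,1]^n$, obtained from one of the charts by an affine map with rational coefficients. A box and a non-zero symmetric $2$-tensor $a$ with constant rational coefficients define a \emph{test space}
\[
E:=\{\rho(x_1)\chi(x')\,a \mid \rho\in C_c^\infty((-1,1))\}\subset\mc{E}.
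\]
There are countably many test spaces. Every non-empty open cone in $T^*M\setminus0$ contains $\{(x,dx_1) \mid x\in[-1,1]^n\}$ for some box.

\begin{proposition}\label{prop:criterion}
Let $\mc{F}$ be a linear space of smooth sections of a vector bundle over a closed manifold, and let $Z\subset\mc{E}\times\mc{F}$. Suppose that for each $z\in Z$ there are a test space $E$, integers $s,t,k,C$ with $k\geq|s|,|t|$, and a linear map $\mc{L}$ from $\mc{E}\times\mc{F}$ to a normed space, such that:
\begin{enumerate}
\item[(a)] $\|\mc{L}(h,0)\|\leq C\|h\|_k$ for all $h\in\mc{E}$;
\item[(b)] $\|\mc{L}(h,\eta)\|\leq C(\|h\|_k^2+\|\eta\|_k^2)$ whenever $z+(h,\eta)\in Z$ and $\|h\|_k+\|\eta\|_k\leq1/C$;
\item[(c)] $\|e\|_s+\|\eta\|_t\leq C(\|\mc{L}(e,\eta)\|+\|e\|_{s-1}+\|\eta\|_{t-1})$ for all $(e,\eta)\in E\times\mc{F}$.
\end{enumerate}
Then the projection of $Z$ to $\mc{E}$ is negligible.
\end{proposition}

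No uniformity in $z$ is assumed.

\begin{proof}
\emph{1. A two-point estimate.} There are countably many choices of $(E,s,t,k,C)$, so we may assume that one choice serves all of $Z$. Let $z$ and $z+(h,\eta)$ be points of $Z$ as in (b). For every $e\in E$, (a)--(c) give
\[
\|h\|_s+\|\eta\|_t\leq C_1\left(\|h-e\|_k+\|h\|_{s-1}+\|\eta\|_{t-1}+\|h\|_k^2+\|\eta\|_k^2\right),
\]
where $C_1\geq C$ depends only on $C$. By separability, we may further assume that $Z$ has diameter at most $1/(4C_1)$ in $H^{3k}$. The quadratic terms are then absorbed, because $\|h\|_k^2\leq\|h\|_s\|h\|_{3k}$ and $\|\eta\|_k^2\leq\|\eta\|_t\|\eta\|_{3k}$. Let $c$ be the projection onto a sufficiently large finite number of eigenfunctions of $\Delta$, so that
\[
\|h\|_{s-1}+\|\eta\|_{t-1}\leq(4C_1)^{-1}(\|h\|_s+\|\eta\|_t)+|c(h,\eta)|
\]
for a suitable norm on its range. The set $c(Z)$ is bounded. For all $z_i=(g_i,y_i)\in Z$ and $e\in E$ we obtain
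\begin{equation}\label{eq:twopoint}
\|e\|_s\leq C_2\left(\|g_1-g_2-e\|_k+|c(z_1)-c(z_2)|\right).
\end{equation}

\emph{2. Counting.} We show that the projection $\mc{B}$ of $Z$ is thin. Suppose that $\mc{K}$ is compact and that the closure of $\mc{B}+\mc{K}$ contains $\{h_0+h \mid \|h\|_N<\delta\}$, where $N\geq k$. Fix a non-zero $\rho_0\in C_c^\infty((0,1))$. For a large integer $\lambda$, consider the $2^\lambda$ elements $e\in E$ given by
\[
\rho(x_1)=\lambda^{-N-1}\sum_{j=0}^{\lambda-1}\epsilon_j\,\rho_0(\lambda x_1-j),\qquad\epsilon_j\in\{0,1\}.
\]
They satisfy $\|e\|_N<\delta$, and their mutual $L^2$-distances are at least $\lambda^{-N-2}$. Since $\|e-e'\|_0^2\leq\|e-e'\|_s\|e-e'\|_N$, their mutual $H^s$-distances are at least $\lambda^{-2N-4}/(2\delta)$.

Put $r:=\lambda^{-2N-5}$. For each such $e$, choose $z_e=(g_e,y_e)\in Z$ and $\kappa_e\in\mc{K}$ with $\|g_e+\kappa_e-h_0-e\|_k\leq r$. The set $\mc{K}$ is bounded in every Sobolev space. By Weyl's law it lies within $O(\lambda^{-\infty})$, in $H^k$, of a bounded subset of the span of the first $\lceil\lambda^{1/2}\rceil$ eigenfunctions. Hence $\mc{K}\times c(Z)$ is covered by $\exp(O(\lambda^{1/2}\log\lambda))<2^\lambda$ sets of diameter $r$. Therefore there are $e\neq e'$ with
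\[
\|\kappa_e-\kappa_{e'}\|_k\leq r,\qquad|c(z_e)-c(z_{e'})|\leq r .
\]
Now \eqref{eq:twopoint} gives $\|e-e'\|_s\leq4C_2r$, which is false for large $\lambda$.
\end{proof}

\section{Generic injectivity}\label{sec:linear}

\subsection{A uniform estimate}

The use of Riccati solutions in the Pestov identity follows \cite{DS,PSU}. The second step below is a velocity averaging argument, in the spirit of \cite{GLPS}.

\begin{proposition}\label{prop:apriori}
Let $g_0\in\MA$. There is $C>0$ such that, for all $g$ in a $C^2$-neighbourhood of $g_0$ and all $\eta\in\mc{F}_m$,
\[
\|\eta\|_1\leq C\left(\|QX_g\eta\|_\V+\|\eta\|_0\right).
\]
\end{proposition}

\begin{proof}
\emph{1. The Pestov estimate.} For $g_0$, set $U:=\frac12(U_++U_-)$. By \eqref{eq:riccati},
\[
XU+U^2+R=-\tfrac14(U_+-U_-)^2<0 .
\]
Mollifying in flow boxes approximates both $U$ and $XU$ uniformly, so the strict inequality holds for a smooth symmetric $U$. Regard $U$ as a bilinear form on $T_xM/\R v$ depending on the ray $\R_+v$. It then makes sense for any metric $g$, and $XU+U^2+R$ depends continuously on the $2$-jet of $g$. Hence $XU+U^2+R\leq-\eps<0$ on a $C^2$-neighbourhood of $g_0$.

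For $W:=\nabla_\V\eta$ on the unit tangent bundle of $g$, integration by parts and \eqref{eq:pestov} give
\[
\|XW-UW\|^2+\eps\|W\|^2\leq\|XW\|^2-\langle RW,W\rangle\leq\|\nabla_\V X\eta\|^2 .
\]
Moreover $\nabla_\HH\eta=\nabla_\V X\eta-XW$. The norms defined by $g$ are uniformly equivalent to the background ones, so
\begin{equation}\label{eq:step1}
\|\eta\|_1\leq C(\|X_g\eta\|_\V+\|\eta\|_0).
\end{equation}

\emph{2. The polynomial part.} In view of \eqref{eq:step1}, it remains to prove that for every $\delta>0$,
\begin{equation}\label{eq:step2}
\|(1-Q)X_g\eta\|_\V\leq C\delta\|\eta\|_1+C_\delta(\|QX_g\eta\|_0+\|\eta\|_0).
\end{equation}
Multiplication by a function on $M$ commutes with $Q$, and commutes with $X_g$ up to order zero. So we may assume that $\eta$ is supported in a chart. Restrict homogeneous functions to the Euclidean sphere $|v|=1$, and let $\|\bullet\|_*$ be the norm of $L^2(\R^n_x,H^{-1}(\Ss^{n-1}))$. By \eqref{eq:spray} and Euler's identity,
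\begin{equation}\label{eq:local}
X_g\eta=v\cdot\partial_x\eta+Y\eta ,
\end{equation}
where $Y$ is a first order differential operator on $\Ss^{n-1}$ with coefficients linear in the Christoffel symbols. In particular $\|Y\eta\|_*\leq C\|\eta\|_0$.

Take the Fourier transform in $x$ and apply Lemma \ref{lem:division}(1) with $\omega=\xi/|\xi|$ and $\phi=|\xi|\widehat\eta(\xi,\bullet)$. By Plancherel's theorem, the $\|\bullet\|_*$-distance from each $\partial_{x_i}\eta$ to $L^2(\R^n,P_{m-1})$ is bounded by the right-hand side of \eqref{eq:step2}. Differentiating $\eta=Q\eta$ gives
\[
\partial_{x_i}\eta=Q\partial_{x_i}\eta+(\partial_{x_i}Q)\eta .
\]
Here $Q$ kills $P_{m-1}$, and $1-Q$ has a smooth kernel in each fibre. Hence $\|\partial_x\eta\|_*$ satisfies a bound of the same form. Finally,
\[
\|(1-Q)X_g\eta\|_\V\leq C\|X_g\eta\|_*\leq C(\|\partial_x\eta\|_*+\|\eta\|_0),
\]
which proves \eqref{eq:step2}.
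\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:linear}(1)]
Let $g_j\notin\mc{R}_m$ be Anosov metrics converging in $C^2$ to $g\in\MA$. By Lemma \ref{lem:witness}, there are $u_j\in\mc{F}_m$ with $QX_{g_j}u_j=0$ and $\|u_j\|_0=1$. By Proposition \ref{prop:apriori}, a subsequence converges weakly in $H^1$ and strongly in $L^2$. The limit $u$ is non-zero and $QX_gu=0$. By Lemma \ref{lem:witness}, $g\notin\mc{R}_m$.
\end{proof}

\subsection{Oscillating variations of the metric}

\begin{proof}[Proof of Theorem \ref{thm:linear}(2)]
Fix $m$. By Lemma \ref{lem:witness}, it suffices to apply Proposition \ref{prop:criterion} to
\[
Z:=\{(g,u)\in\MA\times\mc{F}_m \mid u\neq0,\ QX_gu=0\}.
\]
Fix $(g,u)\in Z$. Let $\dot X_h$ be the derivative of $X_g$ in the direction $h$, and put
\[
\mc{L}(h,\eta):=Q(X_g\eta+\dot X_hu),
\]
measured in the norm $\|\bullet\|_\V$. For large $k$, (a) is clear and (b) is Taylor's formula. We prove (c) with $s=t=1$.

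There is a fibre on which $u$ is not a polynomial. By Lemma \ref{lem:restriction}, there are $x,\xi,a$ such that $a(v,v)\,\partial_{\xi^\sharp}u(x,v)$ is not a polynomial on $\ker\xi$, the derivative being taken in $v$. This condition is open in $(x,\xi,a)$ and conic in $\xi$. So there is a test space $E$ such that it holds at $(x,dx_1,a)$ for all $x\in[-1,1]^n$.

For $e=\rho(x_1)\chi(x')a$, the formula for the Christoffel symbols gives
\[
\dot X_eu=\rho'(x_1)\chi(x')\,b+\rho(x_1)\,b_0,\qquad
b:=\tfrac12a(v,v)\,g^{1i}\partial_{v_i}u-v_1\,g^{ij}a_{jl}v_l\,\partial_{v_i}u ,
\]
where $b_0$ is smooth and independent of $\rho$. By the choice of $E$, Lemma \ref{lem:division}(2) applies to $b(x,\bullet)$ for each $x\in[-1,1]^n$. After renormalization, the function it provides also works at nearby points. Given $\delta>0$, a partition of unity thus yields a smooth $\psi(x,v)$ with
\[
\psi(x,\bullet)\perp P_m,\qquad\int_{\Ss^{n-1}}\psi b\,dv=1,\qquad\|v_1\psi(x,\bullet)\|_{L^2}<\delta .
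\]

Multiply $\mc{L}(e,\eta)$ by $\chi\psi$ and integrate in $(x',v)$. The projection $Q$ may be dropped, since $\psi\perp P_m$. Use \eqref{eq:local} and integrate by parts in $x'$ and $v$. The result is
\[
\rho'(x_1)+\iint\chi\,v_1\psi\,\partial_{x_1}\eta\,dx'dv=\iint\chi\psi\,\mc{L}(e,\eta)\,dx'dv+O_\delta\left(|\rho(x_1)|+\|\eta(x_1,\bullet)\|_{L^2}\right).
\]
Taking $L^2$-norms in $x_1$, we get
\[
\|e\|_1\leq C\delta\|\eta\|_1+C_\delta\left(\|\mc{L}(e,\eta)\|_\V+\|e\|_0+\|\eta\|_0\right),
\]
with $C$ independent of $\delta$. On the other hand, Proposition \ref{prop:apriori} gives
\[
\|\eta\|_1\leq C\left(\|\mc{L}(e,\eta)\|_\V+\|e\|_1+\|\eta\|_0\right).
\]
For small $\delta$ these two inequalities imply (c).
\end{proof}

\section{Smoothness of conjugacies}\label{sec:smooth}

We now prove Theorem \ref{thm:smooth}. The manifolds have dimension $2d+1$, the contact forms are $\alpha,\alpha'$, and primes refer to the second flow. The notation of this section is independent of \S\ref{sec:criterion} and \S\ref{sec:linear}.

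\subsection{Preliminary remarks}

The following facts are classical \cite{FH,PSW}. One has $\ker\alpha=E_s\oplus E_u$, so the strong stable and unstable leaves $W^s,W^u$ are Legendrian. Local leaves are uniformly bounded in every $C^k$-norm. The map $\Phi$ preserves both strong foliations. There is $\theta\in(0,1)$ such that $\Phi^{\pm1}$ are $\theta$-H\"older, and such that the local leaves of both flows depend $\theta$-H\"older continuously on their base point in the $C^0$-topology.

Around each point $o$, choose Darboux coordinates $(u,s,t)\in\R^d\times\R^d\times\R$, of uniform size and with uniformly bounded derivatives, such that
\[
\alpha=dt-s\cdot du,\qquad W^s_{\mathrm{loc}}(o)=\{u=0,\ t=0\},\qquad E_u(o)=\{ds=dt=0\}.
\]
The flow is generated by $\partial_t$. Unstable and stable leaves passing near $o$ are Legendrian graphs, so they have the form
\[
\{(u,\nabla G(u),G(u))\},\qquad\{(\nabla S(s),\,s,\,s\cdot\nabla S(s)-S(s))\}.
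\]
The generating functions $G,S$ are defined on a fixed small ball, on which their Hessians have norm at most $1/2$.

The orbit joining these two leaves is determined by $s=\nabla G(u)$ and $u=\nabla S(s)$. The time it takes from the stable leaf to the unstable one is
\[
\mathbf{T}(G,S):=G(u)+S(s)-s\cdot u .
\]
The point $(u,s)$ is a critical point of the right-hand side. Therefore
\begin{equation}\label{eq:variation}
\frac{d}{d\tau}\Big|_{\tau=0}\mathbf{T}(G+\tau\dot G,S)=\dot G(u).
\end{equation}
If $G',S'$ generate the images of the two leaves in the chart at $\Phi(o)$, then
\begin{equation}\label{eq:temporal}
\mathbf{T}(G,S)=\mathbf{T}(G',S'),
\end{equation}
because $\Phi$ preserves time.

\subsection{Polynomial approximation on one leaf}

For $y\in W^s_{\mathrm{loc}}(o)$ near $o$, let $\Phi_y:u\mapsto u'$ be the restriction of $\Phi$ to $W^u_{\mathrm{loc}}(y)$, read in the charts at $o$ and $\Phi(o)$.

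\begin{lemma}\label{lem:oneleaf}
For every $K\geq1$ there are $\ell,r_0>0$ such that the following holds. For every point $o$ and every $r<r_0$, there are $y\in W^s_{\mathrm{loc}}(o)$ and a polynomial map $R$ of degree $\leq\ell$ with
\[
|\Phi_y(u)-R(u)|\leq r^K\qquad\text{for }|u|\leq r .
\]
\end{lemma}

\begin{proof}
Put $\varrho:=r^{\theta^2/2}$ and fix an integer $N>1+2K/\theta^2$. Constants may depend on $N$, but not on $o$ or $r$, and $r$ is small.

Let $\mc{Y}\subset W^s_{\mathrm{loc}}(o)$ be the preimage under $\Phi$ of $\{(0,s',0) \mid |s'|\leq\varrho^{1/4}\}$. For $y\in\mc{Y}$, let $G_y,G'_y$ generate the unstable leaves of $y$ and $\Phi(y)$. Each point $w\in W^u_{\mathrm{loc}}(y)$ with $y\in\mc{Y}$ and $|u|\leq r$ gives a pair $(S,S')$, generating the stable leaves of $w$ and $\Phi(w)$. Let $\mc{S}$ be the set of all these pairs. Since $w$ is $O(r)$-close to $y$ and $\Phi(w)$ is $O(r^\theta)$-close to $\Phi(y)$,
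\begin{equation}\label{eq:Ssmall}
|\nabla S|,\ |\nabla S'|\leq Cr^{\theta^2}\leq\varrho\qquad\text{for }(S,S')\in\mc{S}.
\end{equation}

\emph{1. Passing to jets.} Let $\mathbf{J}$ be the space of pairs $(G,G')$ of polynomials on $\R^d$ of degree $\leq N$ vanishing at $0$. Let $\gamma(y)\in\mathbf{J}$ be the pair of Taylor polynomials of $G_y,G'_y$ at $0$, and put $\Gamma:=\gamma(\mc{Y})$. The linear map $\varpi(G,G'):=\nabla G'(0)$ sends $\Gamma$ onto the ball of radius $\varrho^{1/4}$.

Interpolating between the H\"older bound in $C^0$ and the uniform bounds in $C^k$ gives
\[
|\gamma(y)-\gamma(o)|\leq C\varrho^{\theta^2/8}.
\]
So $\Gamma$ lies in the ball $\mathbf{B}\subset\mathbf{J}$ with centre $\gamma(o)$ and radius $\varrho^\kappa$, where $\kappa:=\theta^2/9$.

Let $(S,S')\in\mc{S}$ and $(G,G')\in\mathbf{B}$. By \eqref{eq:Ssmall}, the map $u\mapsto\nabla S(\nabla G(u))$ is a uniform contraction of $\{|u|\leq\varrho\}$. Let $\bar u$ be its fixed point, and define $\bar u'$ likewise. The function
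\[
q(G,G'):=\mathbf{T}(G,S)-\mathbf{T}(G',S')
\]
is thus defined on $\mathbf{B}$. By the implicit function theorem, its derivatives of each order are uniformly bounded. By \eqref{eq:variation},
\begin{equation}\label{eq:dq}
dq(\dot G,\dot G')=\dot G(\bar u)-\dot G'(\bar u').
\end{equation}
On $\{|u|\leq\varrho\}$, the functions $G_y,G'_y$ differ from their Taylor polynomials by $O(\varrho^N)$ in $C^1$. This substitution changes the fixed points and the values of $\mathbf{T}$ by $O(\varrho^N)$. Hence \eqref{eq:temporal} gives $|q|\leq C\varrho^N$ on $\Gamma$.

\emph{2. Differentiating.} Each $q$ is within $O(\varrho^N)$, in $C^1(\mathbf{B})$, of its Taylor polynomial of degree $\lceil N/\kappa\rceil$ at $\gamma(o)$. Apply Lemma \ref{lem:markov} with this degree and $\eps=\varrho^{1/4}$. We obtain $y\in\mc{Y}$ and a right inverse $W$ of $\varpi$ such that
\[
\|W\|\leq C\varrho^{-1/4},\qquad\|dq_{\gamma(y)}\circ W\|\leq C\varrho^{N-1/4}\quad\text{for all }(S,S')\in\mc{S}.
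\]
The first bound comes from applying the lemma to the coordinates of $\mathbf{J}$.

Write $We_j=(A_j,A'_j)$ for the standard basis $(e_j)$ of $\R^d$. The polynomial maps $A=(A_j)$ and $A'=(A'_j)$ have coefficients $O(\varrho^{-1/4})$. Since $\varpi W$ is the identity, $A'(u')=u'+B(u')$, where $B$ vanishes to second order at $0$.

Given $|u|\leq r$, take the pair $(S,S')$ attached to the point of $W^u_{\mathrm{loc}}(y)$ with coordinate $u$. At $\gamma(y)$ we then have $\bar u=u+O(\varrho^N)$ and $\bar u'=\Phi_y(u)+O(\varrho^N)$. So \eqref{eq:dq} yields
\begin{equation}\label{eq:matching}
\Phi_y(u)=A(u)-B(\Phi_y(u))+O(\varrho^{N-1/4}),\qquad|u|\leq r .
\end{equation}

\emph{3. Solving.} We have $|\Phi_y(u)|\leq\varrho$, and $B$ is $\varrho^{1/2}$-Lipschitz on $\{|u'|\leq2\varrho\}$. Set $R_0:=0$ and $R_{j+1}:=A-B\circ R_j$. By \eqref{eq:matching} and induction, on $\{|u|\leq r\}$ we have $|R_j-\Phi_y|\leq\varrho$ and
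\[
|R_{j+1}-\Phi_y|\leq\varrho^{1/2}|R_j-\Phi_y|+C\varrho^{N-1/4}.
\]
The polynomial $R:=R_{2N}$ has degree at most $N^{2N}$, and $|R-\Phi_y|\leq\varrho^{N-1}\leq r^K$.
\end{proof}

\subsection{From one leaf to all leaves}

Lemma \ref{lem:oneleaf} does not let us choose the leaf. We use the flow to bring that leaf very close to a prescribed one. The degrees stay bounded because the time interval is cut into a bounded number of pieces.

\begin{lemma}\label{lem:allleaves}
The restrictions of $\Phi$ to local unstable leaves are smooth, with uniform bounds in every $C^k$-norm.
\end{lemma}

\begin{proof}
Let $\psi$ be the restriction of $\Phi$ to $W^u_{\mathrm{loc}}(p)$, read in the $u$-coordinates at $p$ and $\Phi(p)$ on a small ball of fixed radius. Fix an integer $K\geq2$. We claim that on every small ball $B(u_0,\delta)$, the map $\psi$ is within $C\delta^K$ of a polynomial of degree $\leq\ell$, where $C$ and $\ell$ depend only on $K$.

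The claim implies the lemma. Indeed, we may take $\ell\geq K$, and the finite differences of $\psi$ of order $\ell+1$ and step $h$ are $O(|h|^K)$. By the characterization of H\"older--Zygmund spaces through differences, $\psi$ is uniformly $C^{K-1}$ on a smaller ball.

To prove the claim, choose $\lambda,\Lambda>0$ such that stable distances contract like $Ce^{-\lambda t}$, and such that the $j$-th derivatives of $\varphi_t$ and $\varphi'_t$ are $O_j(e^{j\Lambda|t|})$. Put
\[
t_0:=\frac{\theta}{2\Lambda}\log\frac1\delta,\qquad T:=Jt_0 ,
\]
where the integer $J=J(K)$ is so large that $e^{-\lambda T}\leq\delta^{K/\theta^2}$. Let $x\in W^u_{\mathrm{loc}}(p)$ have coordinate $u_0$. Apply Lemma \ref{lem:oneleaf} at $o:=\varphi_{-T}(x)$, with $r=\delta^{1/2}$ and with an exponent $2L$ to be chosen.

The resulting point $y$ satisfies $\dist(\varphi_T(y),x)\leq C\delta^{K/\theta^2}$. Let $\widetilde\psi$ be the restriction of $\Phi$ to the local unstable leaf of $\varphi_T(y)$, in the same coordinates as $\psi$. The H\"older continuity of the leaves and of $\Phi$ gives $|\psi-\widetilde\psi|\leq C\delta^K$. It remains to approximate $\widetilde\psi$.

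Since $\Phi=\varphi'_T\circ\Phi\circ\varphi_{-T}$, the map $\widetilde\psi$ is the composition of the following $2J+5$ maps:
\begin{itemize}
\item the parametrization of the leaf of $\varphi_T(y)$, then $J$ copies of $\varphi_{-t_0}$, then the $u$-coordinate at $o$;
\item the map $\Phi_y$;
\item the parametrization of the leaf of $\Phi(y)$, then $J$ copies of $\varphi'_{t_0}$, then the $u$-coordinate at $\Phi(p)$.
\end{itemize}
Follow the image of $B(u_0,\delta)$ along this chain. Before $\Phi_y$ it stays within $O(\delta)$ of the orbit of $y$, because unstable leaves contract in the past. After $\Phi_y$ it has diameter $O(\delta^\theta)$, being the image under $\Phi$ of one of the earlier sets.

Read each map other than $\Phi_y$ in charts, on a ball of radius $O(\delta^\theta)$ that contains the $\delta$-neighbourhood of the relevant set. Its $j$-th derivatives are $O_j(\delta^{-j\theta/2})$. So it is within $O(\delta^L)$ of its Taylor polynomial of degree $\lceil2L/\theta\rceil$. By Lemma \ref{lem:oneleaf}, $\Phi_y$ too is within $\delta^L$ of a polynomial of bounded degree, on $\{|u|\leq\delta^{1/2}\}$.

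Compose these $2J+5$ polynomials. If the error before one step is $\eps\leq\delta$, the error after it is at most $C\delta^{-1}\eps^\theta+C\delta^L$. The number of steps depends only on $K$. Hence, for $L=L(K)$ large and $\delta$ small, all errors are at most $\delta^K$. The degree of the composition depends only on $K$, which proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:smooth}]
By Lemma \ref{lem:allleaves} and the conjugacy relation, $\Phi$ is uniformly smooth along weak unstable leaves. Reversing time, it is uniformly smooth along strong stable leaves. Journ\'e's lemma \cite{Jou} states that a map which is uniformly smooth along two transverse continuous foliations with uniformly smooth leaves is smooth. So $\Phi$ is smooth, and by symmetry so is $\Phi^{-1}$.

The forms $\Phi^*\alpha'$ and $\alpha$ both vanish on $E_s\oplus E_u$ and equal $1$ on $X$, so they coincide. The statement on volumes follows from (L1), since the volume of $(M,g)$ is a dimensional constant times $\int_{SM}|\alpha\wedge(d\alpha)^{n-1}|$.
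\end{proof}

\section{Generic rigidity of the marked length spectrum}\label{sec:nonlinear}

Let $g,g'\in\MA$ satisfy $L_g=L_{g'}$, and let $\Phi:SM\to S'M$ be given by (L1). By Theorem \ref{thm:smooth}, $\Phi$ is smooth and preserves the Liouville forms, so $\Pi\Phi^*=\Phi^*\Pi'$. Let $\V'\subset T(SM)$ be the pullback by $\Phi$ of the vertical bundle of $S'M$, and let $\V'^*\subset T^*(SM)\setminus0$ be its annihilator. Define
\[
\Lambda':=E_s^*\cup E_u^*\cup\bigcup_{t\in\R}\widehat\varphi_t(\V'^*\cap\mathrm{Char}).
\]
This cone is closed. Indeed, $\V'$ is transverse to $E_s$ and $E_u$, so $\widehat\varphi_t(\V'^*\cap\mathrm{Char})$ accumulates only on $E_s^*\cup E_u^*$ as $|t|\to\infty$. By (P2), for every distributional $2$-tensor $\eta$,
\begin{equation}\label{eq:wf}
\WF(\Pi\Phi^*\pi_2^*\eta)\subset\Lambda' .
\end{equation}

\subsection{Comparing the vertical bundles}

\begin{lemma}\label{lem:isometry}
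If $\V^*\cap\mathrm{Char}\subset\Lambda'$, then $g=F^*g'$ for a diffeomorphism $F$ homotopic to the identity.
\end{lemma}

\begin{proof}
The map $w\mapsto\imath_wd\alpha$ commutes with the flow. It identifies $\V\setminus0$ with $\V^*\cap\mathrm{Char}$, and $\V'\setminus0$ with $\V'^*\cap\mathrm{Char}$. The assumption therefore says that, for all $z\in SM$ and $w\in\V(z)$, the $g'$-Jacobi field
\[
J_w(t):=d(\pi\circ\varphi'_t\circ\Phi)(w)
\]
vanishes at some time. Since $d\Phi(\V(z))$ is Lagrangian, only countably many times occur as $w\neq0$ varies. A real vector space of finite dimension is not a countable union of proper subspaces. So all the $J_w$ vanish at a common time $\tau(z)$, which is unique because $g'$ has no conjugate points.

Thus $d\varphi_{\tau(z)}(\V(z))=\V'(\varphi_{\tau(z)}(z))$. As $t\to\pm\infty$, $d\varphi_t(\V)$ converges uniformly to $E_u$ or $E_s$, and both are transverse to $\V'$. Hence $\tau$ is bounded. Its graph is closed, so it is continuous. For a local non-vanishing section $w$ of $\V$, it is a simple zero of $t\mapsto\langle J_w,\dot J_w\rangle$. So $\tau$ is smooth.

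Put $\Psi(z):=\varphi'_{\tau(z)}(\Phi(z))$ and $F:=\pi\circ\Psi$. Viewing $\Psi(z)$ as a vector tangent to $M$, we have
\[
dF(w)=d\tau(w)\,\Psi(z),\qquad w\in\V(z).
\]
Suppose that $d\tau|_{\V}\neq0$ at some point. Near this point, on its fibre, $F=c\circ\tau$ for a curve $c$, and $\Psi=\dot c\circ\tau$. Then $\Phi$ is constant on the local level sets of $\tau$ in the fibre. These have dimension $n-2\geq1$, which contradicts injectivity. Hence $\tau$ and $F$ depend only on $x\in M$.

Differentiating along the flow now gives
\[
dF_x(v)=(1+d\tau_x(v))\,\Psi(x,v).
\]
The $g'$-norm of the left-hand side is even in $v$. So $|1+d\tau(v)|=|1-d\tau(v)|$, and $\tau$ is constant. Thus $F$ is a local isometry. It is bijective because $dF|_{SM}=\varphi'_\tau\circ\Phi$ is. Finally, $F\circ\pi$ is homotopic to $\pi$, so $F$ induces the identity on $\pi_1(M)$ up to conjugation. As $M$ is aspherical, $F$ is homotopic to the identity.
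\end{proof}

\subsection{The linearized problem}

Set
\[
\mc{L}(h,\eta):=\Pi(\pi_2^*h-\Phi^*\pi_2^*\eta).
\]
By (P2), this operator is continuous on distributions.

\begin{lemma}\label{lem:linearized}
Suppose that $\V^*\cap\mathrm{Char}\not\subset\Lambda'$, and let $b$ be any metric. There are a test space $E$, an integer $t$ and $C>0$ such that, for all $e\in E$ and all $\eta\in\mc{E}$ with $D_b^*\eta=0$,
\[
\|e\|_{-2}+\|\eta\|_t\leq C\left(\|\mc{L}(e,\eta)\|_{-1}+\|e\|_{-3}+\|\eta\|_{t-1}\right).
\]
\end{lemma}

\begin{proof}
There are $(x_0,v_0)\in SM$ and $\xi_0\neq0$ with $\xi_0(v_0)=0$ and $\xi_0\circ d\pi_{(x_0,v_0)}\notin\Lambda'$. The cone $\Lambda'$ is closed and symmetric. So we can choose a cutoff $\beta\geq0$ with $\beta(x_0,v_0)=1$, and a symmetric open cone $O\ni(x_0,\xi_0)$, such that:
\begin{itemize}
\item $\xi\circ d\pi_{(x,v)}\notin\Lambda'$ whenever $(x,\xi)\in O$ and $(x,v)\in\supp\beta$;
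\item $\beta$ does not vanish identically on $S_xM\cap\ker\xi$ for $(x,\xi)\in O$.
\end{itemize}
Choose a box with $(x,dx_1)\in O$ for $x\in[-1,1]^n$. Let $E$ be its test space with $a$ positive definite. The map $\Pi\pi_2^*:H^{-2}\to\mc{D}'$ is continuous, so by the Banach--Steinhaus theorem its range lies in some $H^{-r}$, with $r\geq1$ an integer. Put $t:=-r-1$.

Consider the pairs $(e,\eta)$ such that $e$ is in the $H^{-3}$-closure of $E$, $\eta\in H^{t-1}\cap\ker D_b^*$, and $\mc{L}(e,\eta)\in H^{-1}$. They form a Banach space for the norm on the right-hand side of the desired estimate. By the closed graph theorem, it suffices to show that each such pair lies in $H^{-2}\times H^t$.

Write $e=\sigma a$, where $\sigma=\rho\otimes\chi$ and $\rho$ is a distribution supported in $[-1,1]$. Then $\WF(\sigma)\subset O$. By \eqref{eq:wf} and the first property of $O$, the distribution $\pi_{0*}\beta\,\Pi\Phi^*\pi_2^*\eta$ is microlocally smooth on $O$. Hence $\pi_{0*}\beta\,\Pi\pi_2^*(\sigma a)$ is microlocally in $H^{-1}$ on $O$. By (P4) and the second property of $O$, the scalar operator $\sigma\mapsto\pi_{0*}\beta\,\Pi\pi_2^*(\sigma a)$ is elliptic of order $-1$ near $\WF(\sigma)$. Therefore $e\in H^{-2}$.

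It follows that $\Phi^*\Pi'\pi_2^*\eta=\Pi\pi_2^*e-\mc{L}(e,\eta)\in H^{-r}$, and so $\Pi'_2\eta\in H^{-r}$. Decompose $\eta=D_{g'}p+\eta_0$ with $D_{g'}^*\eta_0=0$. By (P3), $\eta_0\in H^t$. Moreover $D_b^*D_{g'}p=-D_b^*\eta_0\in H^{t-1}$. The operator $D_b^*D_{g'}$ has the same principal symbol as the elliptic operator $D_b^*D_b$. Thus $p\in H^{t+1}$ and $\eta\in H^t$.
\end{proof}

\subsection{Proofs of the rigidity statements}

\begin{proof}[Proof of Theorem \ref{thm:nonlinear}]
For $b\in\MA$, let $Z_b$ be the set of pairs $(g,g')$ of Anosov metrics such that $L_g=L_{g'}$, $D_b^*g'=0$, and no isometry between $g$ and $g'$ is homotopic to the identity. Countably many of the neighbourhoods in (L3) cover $\MA$. So the non-rigid metrics are covered by the projections of countably many $Z_b$. We apply Proposition \ref{prop:criterion} to $Z_b$, with $\mc{F}=\mc{E}\cap\ker D_b^*$.

Fix $(g,g')\in Z_b$ and take $\mc{L}$ as above, with values in $H^{-1}(SM)$. Condition (a) follows from (P1). Condition (c) follows from Lemmas \ref{lem:isometry} and \ref{lem:linearized}.

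For (b), suppose that $L_{g+h}=L_{g'+\eta}$ with $h,\eta$ small. Apply (L2) to $g$ and to $g'$. Since $\Phi$ maps $\gamma_g(c)$ to $\gamma_{g'}(c)$, the H\"older function
\[
\tfrac12\pi_2^*h+r_h-\Phi^*\left(\tfrac12\pi_2^*\eta+r'_\eta\right)
\]
has zero integral on every periodic orbit. By the Liv\v{s}ic theorem and (P1), it lies in the kernel of $\Pi$. Hence $\mc{L}(h,\eta)=2\Pi(\Phi^*r'_\eta-r_h)$. By (P1) again, the $H^{-1}$-norm of this is $O(\|h\|_k^2+\|\eta\|_k^2)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:families}]
The set $\mc{B}:=\MA\setminus\mc{G}$ is negligible, so $\mc{B}-\mc{K}$ is meagre. This is the first claim.

The closure of a thin set is thin, so $\mc{B}$ is covered by countably many closed thin sets $\mc{B}_j$. Let $\mathbb{D}$ be a closed disc of any dimension and let $F:(\mathbb{D},\partial\mathbb{D})\to(\MA,\mc{G})$ be continuous. Consider the Fr\'echet space of continuous maps $H:\mathbb{D}\to\mc{E}$ vanishing on $\partial\mathbb{D}$. For a compact set $\mathbb{D}'$ in the interior of $\mathbb{D}$, the condition $(F+H)(\mathbb{D}')\cap\mc{B}_j=\emptyset$ is open. It is also dense: add to $H$ a small $h\notin\mc{B}_j-(F+H)(\mathbb{D}')$, multiplied by a cutoff equal to $1$ on $\mathbb{D}'$.

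By Baire's theorem there is an arbitrarily small $H$ such that $F+H$ takes values in $\mc{G}$. The homotopy $F+\tau H$, $0\leq\tau\leq1$, stays in $\MA$ and is constant on $\partial\mathbb{D}$. This proves the second claim.
\end{proof}

\section{Manifolds with boundary}\label{sec:boundary}

A metric on a compact connected manifold $\Sigma$ with boundary is \emph{simple} if the boundary is strictly convex and there are neither conjugate points nor trapped geodesics. In that case $\Sigma$ is a ball. Call a simple metric $g$ \emph{boundary rigid} if every simple metric with the same distances between boundary points is isometric to $g$ by a diffeomorphism fixing $\partial\Sigma$ pointwise.

Michel \cite{Mic} conjectured that all simple metrics are boundary rigid. This is known on surfaces \cite{PU}, near the Euclidean metric \cite{BI}, and under a convex foliation condition \cite{SUV} which simple metrics need not satisfy \cite{Lam}. Stefanov and Uhlmann \cite{SU} proved local uniqueness near generic simple metrics, and uniqueness for generic \emph{pairs}. The next statement allows every competitor.

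\begin{corollary}[of Theorem \ref{thm:nonlinear} and \cite{CEG}]
If $\dim\Sigma\geq3$, the boundary rigid metrics form a residual subset of the simple metrics on $\Sigma$, for the $C^\infty$-topology.
\end{corollary}

\begin{proof}
We pass to a closed manifold by gluing, as in \cite{CEG,EL}. By \cite{CEG}, every simple $(\Sigma,g)$ embeds isometrically in a closed Anosov manifold $(M,\widehat g)$ of the same dimension. We first show that $g$ is boundary rigid whenever $\widehat g$ is rigid.

Let $g'$ be simple with the same boundary distances as $g$. After a diffeomorphism fixing $\partial\Sigma$, the two metrics have the same Taylor series along $\partial\Sigma$ \cite{LSU}. Geodesics entering $\Sigma$ with the same vector then leave it at the same time and with the same vector \cite{Mic}. Replacing $g$ by $g'$ inside $\Sigma$ gives a smooth metric $\widehat g'$ on $M$.

Define $\Phi(z):=\varphi'_t(\varphi_{-t}(z))$, where $t$ is any time at which $\varphi_{-t}(z)$ lies outside $\Sigma$. This does not depend on $t$, so $\Phi$ is a smooth conjugacy, equal to the identity outside $\Sigma$. Thus $\widehat g'$ is Anosov. Since $\Sigma$ is simply connected, $L_{\widehat g'}=L_{\widehat g}$. Therefore $\widehat g=\phi^*\widehat g'$ with $\phi$ homotopic to the identity.

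Lift $\phi$ and $\Phi$ to the universal cover so that both move base points a bounded distance, and so that $\Phi$ is the identity outside the preimage of $\Sigma$. They send a given $\widehat g$-geodesic to two $\widehat g'$-geodesics at bounded distance, hence to the same one. So if $x$ lies outside the preimage of $\Sigma$, every $\widehat g'$-geodesic through $x$ passes through $\phi(x)$. As there are no conjugate points, $\phi(x)=x$. Hence $\phi$ restricts to an isometry from $(\Sigma,g)$ to $(\Sigma,g')$ fixing the boundary.

Now fix a simple metric $g_0$ and an Anosov extension $\widehat g_0$. A continuous linear extension operator identifies $\mc{E}$ with the product of $C^\infty(\Sigma,\otimes^2_ST^*\Sigma)$ and the space of tensors vanishing on $\Sigma$. Take a neighbourhood $U\times V\subset\MA$ of $\widehat g_0$, with $U$ consisting of simple metrics. Let $A\subset U$ be the set of metrics that are not boundary rigid. By the above and Theorem \ref{thm:nonlinear}, $A\times V$ is meagre. By the Kuratowski--Ulam theorem, so is $A$. Countably many such $U$ cover the simple metrics.
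\end{proof}

\end{document}
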